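\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\renewcommand{\phi}{\varphi}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ss}{\mathbb{S}}
\newcommand{\Oh}{\widehat{O}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\calo}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\THH}{\operatorname{THH}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\Ann}{\operatorname{Ann}}
\newcommand{\Df}{\operatorname{Df}}
\newcommand{\id}{\operatorname{id}}

\title{Universal denominators for non-commutative Hodge-to-de Rham degeneration}
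\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\tableofcontents

\section*{Introduction}

For an associative algebra, Hochschild homology takes the place of differential forms, and cyclic homology takes the place of de Rham cohomology. The spectral sequence between them is the non-commutative Hodge-to-de Rham spectral sequence. D. Kaledin \cite{K1} studied its degeneration by the method of Deligne and Illusie \cite{DI}. He considers a sheaf of algebras on a site of cohomological dimension $m$, with diagonal bimodule of flat dimension $n$ and with finite-dimensional Hochschild homology. He proves degeneration in odd characteristic $p>n+m$ if the algebra lifts to the second Witt vectors, and deduces a theorem over a finitely generated ring $O$ \cite[Theorems 6.1, 6.4]{K1}. The deduction discards a closed subset of $\operatorname{Spec}O$ that contains all the small primes.

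Degeneration for smooth and proper DG algebras in characteristic $0$, conjectured by Kontsevich and Soibelman, was then proved in \cite{K2}, \cite{K3}. A. Mathew \cite{M} gave another proof. It applies to liftable DG algebras in characteristic $p$ whose Hochschild homology lies in degrees $[-p,p]$. These theorems also exclude the small primes. Some restriction is necessary, since A. Petrov \cite{Pe} found liftable varieties of dimension $p+1$ whose classical spectral sequence does not degenerate.

\medskip

In this paper we keep all the primes, and show that degeneration holds up to a universal integer. For $h\geq1$, put
$$
D(h)=h!\cdot\prod_p p^{\lfloor (h-1)/(p-1)\rfloor}.
$$
The first values are $1$, $4$, $72$, $576$, and the prime divisors of $D(h)$ are the primes $p\leq h$. Let $O$ be a smooth $\Z$-algebra of any dimension. We prove the following.
\begin{itemize}
\item For a sheaf of $O$-algebras as above, with finitely generated Hochschild homology and $n+m\leq2h+2$, all the differentials of the spectral sequence are killed by $D(h)$. For a smooth and proper DG algebra over $O$ with Hochschild amplitude $[-d,d]$, $d\geq2$, they are killed by $D(d-1)$ (Theorem~\ref{main}).
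\item For such a DG algebra, the circle action on the Hochschild complex is trivial up to a universal isogeny. This gives one bound that holds after every base change $O\to O'$, however ramified or singular $O'$ may be (Theorem~\ref{isog}).
\item The growth of $D$ is optimal up to a constant factor in the exponent. For every odd $p$ and every $l$, there is a smooth projective scheme of relative dimension $4pl$ that needs the denominator $p^l$ (Theorem~\ref{example}).
\end{itemize}
The first statement extends to regular rings $O$, with a constant that depends on $O$ (Theorem~\ref{regular}). We do not determine the exact optimal constant. We also work over a ring of characteristic $0$ throughout, so we do not recover the theorems that only assume a lifting modulo $p^2$.

\section{A general overview.}

\subsection{The setting.}

Degrees are homological, and tensor products of complexes and quotients such as $M/q$ are derived. Let $O$ be a regular Noetherian ring of finite dimension.

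\begin{defn}\label{adm}
An {\em admissible algebra} $A$ over $O$ is one of the following.
\begin{enumerate}
\item[(a)] A smooth and proper DG algebra over $O$.
\item[(b)] A sheaf of flat associative unital $O$-algebras on a site $\langle Z,J\rangle$ with enough points, such that the diagonal bimodule has a flat resolution of finite length $n$, the cohomology of abelian sheaves on the site vanishes above some degree $m$, and the $O$-modules $HH_i(A)$ are finitely generated.
\end{enumerate}
\end{defn}

We write $CH(A)$ for the Hochschild complex of $A$ over $O$. In case (b), this means the derived global sections of the Hochschild complex of sheaves. It is a perfect complex with an action of the circle $S^1$. We say that $A$ has {\em amplitude} $[a,b]$ if $CH(A)$ is quasiisomorphic to a complex of finitely generated projective modules in degrees $a,\dots,b$. This can be checked over the residue fields. In case (b) the amplitude is $[-m,n]$, and for a smooth proper scheme of relative dimension $d$ it is $[-d,d]$.

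Negative and periodic cyclic homology are the homology of $CH(A)^{hS^1}$ and $CH(A)^{tS^1}$. The {\em defect} of $A$ is
$$
\Df(A)=\Ker\bigl(HC^-_*(A)\to HP_*(A)\bigr).
$$
Replacing $CH(A)$ by $CH(A)/q$, we obtain $\Df(A;\Z/q)$. The defect is the $u$-power torsion in $HC^-_*(A)$, where $u$ is the periodicity generator of degree $-2$. By the Connes exact sequence, the cokernel of $HC^-_*(A)\to HH_*(A)$ embeds into it. Hence, if an integer $D$ kills $\Df(A)$, then $D\cdot HH_*(A)$ consists of permanent cycles, and $D$ kills every differential of the Hodge-to-de Rham spectral sequence.

\subsection{Earlier integral results.}

For smooth projective schemes over the Witt vectors whose dimension is small compared to $p$, integral degeneration is due to Fontaine--Messing \cite{FM} and Kato \cite{Ka}. Li \cite{Li} and Min \cite{Mi} allow small ramification. For DG algebras of small amplitude, Petrov, Vaintrob and Vologodsky \cite{PVV} construct a Fontaine--Laffaille structure on periodic cyclic homology. Gabber and Li \cite{GL} have no restriction on $p$, and bound the torsion in the Breuil--Kisin cohomology of a smooth proper scheme. Breuil--Kisin modules of DG categories were studied by Matsumoto, see \cite[Theorem 3.1]{Ma}.

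\subsection{Plan of the paper.}

The usual proofs of degeneration compare the dimensions of two spectral sequences. At a small prime such a count has an error that grows with the rank of $HH_*(A)$, so we estimate annihilators instead.

In Section~\ref{thh} we use the relative topological Hochschild homology of \cite{BMS2} to deform $HC^-(A)$ along the B\"okstedt class $\sigma$. In Section~\ref{pd} we show that this deformation becomes trivial when $\sigma$ is given divided powers. This produces the factor $h!$, and it plays the part that the Sen operator of \cite{BL} plays for schemes. In Section~\ref{frob} we obtain the second factor of $D(h)$ from the Frobenius map. The idea of comparing an annihilator with its Frobenius twist is taken from \cite{LL} and \cite{GL}; we apply it to the steps of an ascending chain of submodules. The degeneration theorems are proved in Section~\ref{degen}. Section~\ref{exa} contains the examples. They rest on Petrov's observation \cite{Pe} that a Steenrod operation distinguishes the de Rham and the coherent cohomology of a supersingular elliptic curve.

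\section{Topological Hochschild homology.}\label{thh}

Fix a perfect field $k$ of characteristic $p$, and let $W=W(k)$. We use the following computations, see \cite[Section IV.4]{NS} and \cite[Section 6]{BMS2}:
$$
\THH_*(k)=k[\sigma],\qquad
\pi_*\THH(k)^{hS^1}=W[\sigma,u]/(\sigma u-p),
$$
and $\pi_*\THH(k)^{tC_p}=k[u^{\pm1}]$. Here $\deg\sigma=2$. The cyclotomic Frobenius $\phi$ is the usual Frobenius on $k$ and on $W$, and it sends $\sigma$ to a unit multiple of $u^{-1}$.

\subsection{Global sections.}

In case (b) of Definition~\ref{adm}, let $F$ be a presheaf of spectra, with associated sheaf $F^a$, and put
$$
\Gamma(F)=\lim_j R\Gamma(Z,\tau_{\leq j}F^a).
$$
The functor $\Gamma$ is exact, inverts stalkwise equivalences, and lowers connectivity by at most $m$. Therefore it commutes with homotopy orbits of bounded below presheaves under $C_p$ and $S^1$. For such a presheaf we get a natural map $\Gamma(F^{tC_p})\to\Gamma(F)^{tC_p}$, so that a Frobenius map $F\to F^{tC_p}$ induces one on $\Gamma(F)$. In case (a), we let $\Gamma$ be the identity functor.

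\subsection{The Cartier isomorphism.}

The following is a form of the non-commutative Cartier isomorphism of \cite{K1}.

\begin{lemma}\label{cartier}
Let $A$ be admissible over $k$, and let $T=\Gamma\THH(A)$. Then the fiber of $\phi:T\to T^{tC_p}$ is bounded above.
\end{lemma}

\begin{proof}
In case (a), $\phi$ induces an equivalence $T[\sigma^{-1}]\cong T^{tC_p}$ by \cite[Proposition 2.15]{M}. This suffices, since $T/\sigma=CH(A)$ is bounded.

In case (b), suppose first that the site is a point. For any complex $Q$ of $A$-bimodules, there is a Frobenius map
$$
\THH(A;Q)\to\THH(A;Q^{\otimes_Ap})^{tC_p}.
$$
It is natural in the pair $(A,Q)$, and for $Q=A$ it is $\phi$ (\cite[Theorem D and Section 6]{KMN}). Compose it with the projection to $CH(A;Q^{\otimes_Ap})^{tC_p}$. The composition, together with its product with a generator $\varepsilon\in\pi_{-1}k^{tC_p}$, gives a map
$$
\Psi_Q:\THH(A;Q)\oplus\THH(A;Q)[-1]\to CH(A;Q^{\otimes_Ap})^{tC_p}.
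$$
Both sides are exact in $Q$, because the Tate construction kills the induced cross terms in a $p$-th tensor power. For $A=Q=k$, the fiber of $\Psi_Q$ lies in degrees $\leq-3$.

Let $Q=A\otimes V\otimes A$ be a free bimodule, and choose a basis $S$ of $U=V\otimes A$. Each element of $S$ gives a map of pairs $(k,k)\to(A,Q)$. These maps identify $\THH(A;Q)$ with $\bigoplus_S\THH(k)$, as one checks modulo $\sigma$. Moreover, $CH(A;Q^{\otimes_Ap})=U^{\otimes p}$ is the sum of $\bigoplus_Sk$ and a free $k[C_p]$-module. So $\Psi_Q$ is a sum of copies of the map for $(k,k)$, and its fiber lies in degrees $\leq-3$. The same holds for flat $Q$, since $Q$ is a filtered colimit of free bimodules and Tate cohomology of modules commutes with filtered colimits. By exactness, the fiber of $\Psi_A$ lies in degrees $\leq n-3$.

On a general site, the Hochschild complex of sheaves is bounded, so its Tate construction commutes with stalks and with $\Gamma$. By the estimate on stalks, the map $\Psi:T\oplus T[-1]\to(T/\sigma)^{tC_p}$ has a bounded above fiber. Finally, $k=\THH(k)/\sigma$ equivariantly, so that
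$$
(T/\sigma)^{tC_p}=T^{tC_p}\otimes_{\THH(k)^{tC_p}}k^{tC_p}=T^{tC_p}\oplus T^{tC_p}[-1].
$$
Under this identification, $\Psi=\phi\oplus\phi[-1]$.
\end{proof}

\subsection{The relative theory.}

Assume that $O$ is flat over $\Z$. Let $\Oh$ be its completion at a maximal ideal with residue field $k$, and let $x=(x_1,\dots,x_r)$ be a regular system of parameters in $\Oh$. It makes $\Oh$ an algebra over $\Ss[x]=\Ss[\mathbb{N}^r]$, where $\Ss$ is the sphere spectrum. By \cite[Section 11.1]{BMS2}, applied to each variable, $\THH(-/\Ss[x])$ carries a multiplicative Frobenius map $\phi$. This map is semilinear with respect to $x_i\mapsto x_i^p$, and modulo $x$ it is the usual Frobenius.

For an admissible algebra $A$ over $O$, we put
\begin{align*}
B&=\THH(\Oh/\Ss[x])^\wedge, & R&=B^{hS^1},\\
M&=\bigl(\Gamma\THH(A\otimes_O\Oh/\Ss[x])\bigr)^\wedge, & N&=M^{hS^1},
\end{align*}
where the completions are $x$-adic. We also put $H=CH(A)\otimes_O\Oh$ and $N_i=\pi_iN$. The $B$-module $M$ is bounded below, so $M^{tC_p}$ is complete, and $\phi$ extends to a map $M\to M^{tC_p}$. By \cite[Lemma II.4.2]{NS}, it induces a map $\phi:N\to M^{tS^1}$.

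Let $\fS=W[[x]]$. Let $\phi:\fS\to\fS$ be the Frobenius lifting with $\phi(x_i)=x_i^p$; it is finite and free.

\begin{lemma}\label{ring}
We have $\pi_*B=\Oh[\sigma]$ and $\pi_*R=\fS[\sigma,u]/(\sigma u-E)$, where $\fS/E=\Oh$, and $E$ is a unit multiple of $p$ modulo $x$. The Frobenius map acts on $\fS$ by $\phi$ and sends $\sigma$ to a unit multiple of $u^{-1}$.
\end{lemma}

\begin{proof}
Both $B$ and $R$ are complete, and their reductions modulo $x$ are $\THH(k)$ and $\THH(k)^{hS^1}$. These have homotopy in even degrees. Hence so do $B$ and $R$, and $x$ is a regular sequence on their homotopy groups. Lift $\sigma$ and $u$ to $\pi_*R$, and put $E=\sigma u$. Since $k$ is perfect, $W$ lifts uniquely to $\pi_0R$. The descriptions of the homotopy rings follow by Nakayama's Lemma, and $R/u=B$ gives $\fS/E=\Oh$. The Frobenius map sends $x_i$ to $x_i^p$ by construction, and the claims about its values on $W$ and on $\sigma$ can be checked modulo $x$.
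\end{proof}

In particular, $B/\sigma=\Oh$ as an equivariant $B$-module. Since $u$ is a complex orientation, we have $N/u=M$ and $N[u^{-1}]=M^{tS^1}$.

\begin{prop}\label{module}
There is an equivariant equivalence $M/\sigma\cong H$. The $\fS$-modules $N_i$ are finitely generated, and $\phi$ induces isomorphisms
\begin{equation}\label{iso}
\phi^*\pi_i\bigl(N[\sigma^{-1}]\bigr)\cong\pi_i\bigl(N[u^{-1}]\bigr).
\end{equation}
The same holds for $M/q$, $N/q$ and $H/q$, for any integer $q\geq1$.
\end{prop}

\begin{proof}
Put $A_k=A\otimes_Ok$. Both $M/\sigma$ and $H$ map to the completion of the Hochschild complex of $A\otimes_O\Oh$ over $\Oh$. All three objects are complete and reduce to $CH(A_k)$ modulo $x$, so both maps are equivalences.

Since $M$ is bounded below and $\pi_*(M/\sigma)$ is finitely generated over $\Oh$, the module $\pi_*M$ is finitely generated over $\Oh[\sigma]$. Its submodule $\pi_*N/u\pi_*N$ is then finitely generated as well. Since $N$ is $u$-complete, $\pi_*N$ is finitely generated over $\pi_*R$, and each $N_i$ is finitely generated over $\fS$.

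The linearized Frobenius $M\otimes_{\Ss[x],\phi}\Ss[x]\to M^{tC_p}$ is a map of complete $\Ss[x]$-modules. Modulo $x$, it is the map of Lemma~\ref{cartier} for $A_k$. Its fiber is therefore bounded above, and so are the homotopy fixed points of the fiber. This proves \eqref{iso} for $i\gg0$, and the general case follows since $\phi(\sigma)$ is invertible. The argument applies without change modulo $q$.
\end{proof}

\begin{lemma}\label{range}
Let $M$ be any bounded below equivariant $B$-module such that $M/\sigma$ has homotopy in degrees $[a,b]$, and let $N=M^{hS^1}$.
\begin{enumerate}
\item[(i)] We have $\pi_iM=0$ for $i<a$. The map $N_i\to\pi_i(N[u^{-1}])$ is surjective for $i\leq a+1$ and bijective for $i\leq a$.
\item[(ii)] The maps $N_i\to\pi_i(N[\sigma^{-1}])$ and $\pi_iM\to\pi_i(M[\sigma^{-1}])$ are injective for $i\geq b-2$ and bijective for $i\geq b-1$.
\end{enumerate}
\end{lemma}

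\begin{proof}
The lowest homotopy group of $M$ is that of $M/\sigma$, and the fiber of $N\to N[u^{-1}]$ is $M_{hS^1}[1]$. This gives (i). For (ii), note that $M/\sigma$ and $N/\sigma=(M/\sigma)^{hS^1}$ have no homotopy above degree $b$.
\end{proof}

From now on, except in Subsection~\ref{reg.sub}, we assume that $x_1=p$ in $\Oh$, and we denote the variable $x_1\in\fS$ by $z$. Then $z-p$ is a multiple of $E$, and reduction modulo $x$ shows that it is a unit multiple. Rescaling $\sigma$, we arrange that
$$
E=z-p.
$$

\section{Divided powers.}\label{pd}

Let $B'$ be the Hochschild complex of $\Oh$ over $\Oh[w]$, where $w$ acts by $0$, and let $B'_l=\tau_{\leq2l}B'$. Recall that $\pi_*B'$ is the divided power algebra over $\Oh$ on a class of degree $2$. Its basis element $\gamma_j$ has degree $2j$ and weight $j$ in $w$, and the circle acts trivially on each weight component. The ring
$$
R'_l=\pi_*(B'_l)^{hS^1}
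$$
is the truncated divided power algebra over $\Oh[u]$ with basis $\gamma_0,\dots,\gamma_l$, and with a suitable choice of sign, $w=u\gamma_1$.

Map $\Ss[x]$ to $\Oh[w]$ by $z\mapsto p+w$ and $x_i\mapsto x_i$ for $i\geq2$. This gives equivariant ring maps $B\to B'\to B'_l$. The induced map $\pi_*R\to R'_l$ sends $E$ to $w$, and $u$ to a unit multiple of $u$. Hence it sends $\sigma$ to a unit multiple of $\gamma_1$.

By the K\"unneth formula, the Hochschild complex of any $\Oh$-algebra over $\Oh[w]$ is the tensor product of $B'$ and its Hochschild complex over $\Oh$. So the change of base from $\Ss[x]$ to $\Oh[w]$ gives an equivariant $B$-linear map $M\to H\otimes_{\Oh}B'_l$ that lifts $M\to H$. It extends to an equivalence
\begin{equation}\label{triv}
M\otimes_BB'_l\cong H\otimes_{\Oh}B'_l.
\end{equation}
Indeed, both sides are bounded below $B'_l$-modules, and the map is an equivalence after base change to $\Oh$.

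\begin{prop}\label{fact}
For any $l\geq0$, the following holds for $M$, and also for $M/q$.
\begin{enumerate}
\item[(i)] There is an equivariant map of spectra $H\to M/\sigma^{l+1}$ whose composition with the projection to $H$ is multiplication by $l!$.
\item[(ii)] If $y\in N_i$ and $\sigma^ly=0$, then the image $\bar y\in\pi_iH^{hS^1}$ of $y$ is killed by $l!$.
\end{enumerate}
\end{prop}

\begin{proof}
Filter $R'_l$ by the ideals $(\gamma_j,\dots,\gamma_l)$. The graded pieces are shifts of $\pi_*R/\sigma$, so $R'_l$ has projective dimension at most $1$ over $\pi_*R$. The map
$$
\iota:\pi_*R/\sigma^{l+1}\to R'_l
$$
is multiplication by $j!$ on the $j$-th graded piece, up to a unit, so it is injective. The elements $\iota(\sigma)^j/j!$, $j\leq l$, generate the $\pi_*R$-module $R'_l$, so the cokernel of $\iota$ is killed by $l!$. We obtain a $\pi_*R$-linear map
$$
\iota^{-1}\circ l!:R'_l\to\pi_*R/\sigma^{l+1}.
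$$

The equivariant $B$-modules $B'_l$ and $B/\sigma^{l+1}$ are finite extensions of shifts of $B/\sigma$. They lie in the thick subcategory generated by $B$, and homotopy fixed points identify this subcategory with perfect $R$-modules. All the homotopy groups involved lie in even degrees. So by the universal coefficient sequence, maps from $B'_l$ to $B/\sigma^{l+1}$ or to $B/\sigma$, up to homotopy, are the same as maps of the corresponding $\pi_*R$-modules. We get a map $B'_l\to B/\sigma^{l+1}$ that lifts $l!$ times the augmentation $B'_l\to\Oh$. The composition
$$
H\to H\otimes_{\Oh}B'_l\cong M\otimes_BB'_l\to M/\sigma^{l+1}
$$
proves (i).

For (ii), write the image of $y$ in $\pi_*(H\otimes_{\Oh} B'_l)^{hS^1}=\bigoplus_j\pi_*H^{hS^1}\cdot\gamma_j$ as $\sum y_j\gamma_j$. Then $y_0=\bar y$, and the image of $\sigma^ly$ is a unit multiple of $l!\,\bar y\,\gamma_l$.
\end{proof}

\section{Estimates from the Frobenius map.}\label{frob}

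This section is commutative algebra over $\fS$. Fix $h\geq1$, and put
$$
e(h)=\Bigl\lfloor\frac{h-1}{p-1}\Bigr\rfloor,\qquad
E_j=E\,\phi(E)\cdots\phi^{j-1}(E).
$$
For an ideal $J\subset\fS$, we write $\phi(J)$ for the ideal generated by its image. Since $\phi$ is flat, we have $\Ann(\phi^*\fM)=\phi(\Ann\fM)$ for every finitely generated module $\fM$.

\begin{lemma}\label{roots}
Assume that $z^cE_j^h\in\phi^j(J)$ for some $c\geq0$ and $j\geq1$. Then $p^e\in J+(E)$, where
$$
e=\Bigl\lfloor\frac{c}{p^j}+\frac{h(1-p^{-j})}{p-1}\Bigr\rfloor.
$$
In particular, if $c=0$, then $p^{e(h)}\in J+(E)$.
\end{lemma}

\begin{proof}
In $\fS/\phi^j(E)$ we have $p=z^{p^j}$. So for $i<j$, the element $\phi^i(E)=z^{p^i}-p$ is a unit multiple of $z^{p^i}$. Therefore $z^cE_j^h$ is a unit multiple of $p^ez^t$, with $0\leq t<p^j$. The map $\phi^j$ makes $\fS/\phi^j(E)$ a free $\fS/E$-module, with a basis formed by the monomials in $x$ whose exponents are less than $p^j$. Taking the coefficient of $z^t$, we get the first claim. If $c=0$, then $e(p-1)<h$, so that $e\leq e(h)$.
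\end{proof}

The next statement is our main estimate.

\begin{prop}\label{chain}
Let $\fM$ be a finitely generated $\fS$-module, let $\fN\subset\fM$ be a submodule, and let $V:\fN\to\phi^*\fM$ be a linear map whose cokernel is killed by $E^h$. Then $\Ker V$ is killed by an element $f\in\fS$ with $f\equiv p^{e(h)}\bmod E$.
\end{prop}

\begin{proof}
Define an ascending chain of submodules in $\fN$ by
$$
K_0=0,\qquad K_{j+1}=V^{-1}(\phi^*K_j),
$$
and put $J_j=\Ann(K_j/K_{j-1})$. Thus $J_1=\Ann(\Ker V)$.

Take $g\in J_{j+1}$ and $v\in\phi^*K_j$. Then $E^hv=V(y)$ for some $y$, and this $y$ lies in $K_{j+1}$. So $gy\in K_j$, and $gE^hv\in\phi^*K_{j-1}$. This shows that
$$
E^hJ_{j+1}\subset\phi(J_j).
$$
Since $\fM$ is Noetherian, we have $J_{j+1}=\fS$ for some $j\geq1$. Applying the inclusion $j$ times, we get $E_j^h\in\phi^j(J_1)$. It remains to use Lemma~\ref{roots}.
\end{proof}

For base change we need two variants. A {\em module of height $h$} is a finitely generated $\fS$-module $\fM$ with maps $V:\fM\to\phi^*\fM$ and $\psi:\phi^*\fM\to\fM$ whose two compositions are multiplication by $E^h$. We denote by $V_j:\fM\to\phi^{j*}\fM$ and $\psi_j:\phi^{j*}\fM\to\fM$ their iterates. Part (ii) below is of the same kind as the bounds in \cite{LL} and \cite{GL}.

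\begin{lemma}\label{height}
Let $\fM$ be a module of height $h$.
\begin{enumerate}
\item[(i)] If $\psi_j=0$ for some $j\geq1$, then $p^{e(h)}$ kills $\fM/E\fM$.
\item[(ii)] The kernel of $E$ on $\fM$ is killed by $p^{e(h+1)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (i), $V_j\psi_j=E_j^h$ kills $\phi^{j*}\fM$, and Lemma~\ref{roots} applies.

For (ii), note that $p\in(\phi^i(E),\phi^j(E))$ whenever $i\neq j$. Suppose that an associated prime $\fp_j$ of $\fM$ contains $\phi^j(E)$ but not $p$. By faithful flatness, $\phi^*\fM$ has an associated prime $\fp_{j+1}$ with $\phi^{-1}(\fp_{j+1})=\fp_j$. This prime contains $\phi^{j+1}(E)$ but not $p$, so it does not contain $E$. Since $V$ is invertible away from $E$, the prime $\fp_{j+1}$ is associated to $\fM$. Continuing in this way, we get infinitely many distinct associated primes, which is impossible.

So the $E$-power torsion $\mathfrak{T}\subset\fM$ is also the $(p,z)$-power torsion. The formation of the latter commutes with $\phi^*$, so $\mathfrak{T}$ is a module of height $h$. Its annihilator $J$ contains some $z^c$ and satisfies $E^hJ\subset\phi(J)$. Hence $z^cE_j^h\in\phi^j(J)$ for all $j$. For $j\gg0$, the exponent in Lemma~\ref{roots} is at most $\lfloor h/(p-1)\rfloor=e(h+1)$.
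\end{proof}

\section{Hodge-to-de Rham degeneration.}\label{degen}

\subsection{Smooth base rings.}

We can now bound the defect.

\begin{theorem}\label{main}
Let $O$ be a smooth $\Z$-algebra, or the ring of Witt vectors of a perfect field of positive characteristic. Let $A$ be an admissible algebra over $O$ of amplitude $[a,b]$, and let $h\geq1$.
\begin{enumerate}
\item[(i)] If $b-a\leq2h+2$, then $D(h)$ kills $\Df(A)$. In particular, it kills all the differentials in the Hodge-to-de Rham spectral sequence of $A$.
\item[(ii)] If $b-a\leq2h+1$, then $D(h)$ kills $\Df(A;\Z/q)$ for every $q\geq1$.
\end{enumerate}
\end{theorem}

\begin{proof}
The defect commutes with flat base change, so we may pass to the completion $\Oh$ at a maximal ideal. The residue field is perfect, and $p$ is part of a regular system of parameters. Thus the previous sections apply. In case (ii), replace $M$, $N$ and $H$ by their reductions modulo $q$. Enlarging $b$, we assume that $b=a+2h+2$. Then $\pi_bH$ is torsion-free in case (i) and zero in case (ii).

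Let $y\in\pi_iH^{hS^1}$ lie in the defect. Then $y$ is the norm of an element of $\pi_{i-1}H_{hS^1}$, so $y=0$ unless $a<i\leq b$.

Suppose first that $i<b$, and write $i=i_0+2l$, with $i_0\in\{a,a+1\}$ and $0\leq l\leq h$. Since $M$ has no homotopy below degree $a$, the map
$$
\pi_{i-1}M_{hS^1}\to\pi_{i-1}(M/\sigma^{l+1})_{hS^1}
$$
is surjective. By Proposition~\ref{fact}~(i), $l!\,y$ therefore lifts to an element $\tilde y\in N_i$ that is a norm. In other words, $\tilde y$ vanishes in $N[u^{-1}]$.

Put $i_1=i_0+2h\geq b-2$, $\fN=N_{i_1}$ and $\fM=\pi_{i_1}(N[\sigma^{-1}])$. By Lemma~\ref{range}~(ii), $\fM$ is finitely generated and contains $\fN$. By \eqref{iso}, inverting $u$ gives a map
$$
V:\fN\to\pi_{i_1}(N[u^{-1}])\cong\phi^*\fM.
$$
By Lemma~\ref{range}~(i), every element of the target has the form $u^{-h}v$ with $v\in N_{i_0}$. Since $E^hu^{-h}v=V(\sigma^hv)$, the cokernel of $V$ is killed by $E^h$. The element $\sigma^{h-l}\tilde y$ lies in $\Ker V$. So by Proposition~\ref{chain}, we have $\sigma^{h-l}f\tilde y=0$ for some $f\equiv p^{e(h)}\bmod E$. Proposition~\ref{fact}~(ii), applied to $f\tilde y$, gives
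$$
(h-l)!\,l!\,p^{e(h)}\,y=0.
$$
Since $(h-l)!\,l!$ divides $h!$, we conclude that $D(h)y=0$.

If $i=b$, the same argument with $h+1$ in place of $h$ shows that $y$ is torsion. But $\pi_bH^{hS^1}=\pi_bH$ has no torsion, so $y=0$.
\end{proof}

\begin{remark}
Take $h=p-1$. For a sheaf of algebras, we see that the spectral sequence degenerates at the prime $p$ if $2p\geq n+m$, and modulo every power of $p$ if $2p>n+m$. This includes $p=2$. Also, a smooth and proper DG algebra over a field of characteristic $0$ is defined over a smooth $\Z$-algebra by \cite{T}. So Theorem~\ref{main} contains the degeneration theorem of \cite{K3} in characteristic $0$.
\end{remark}

\subsection{Base change.}

The Hochschild homology groups need not be flat over $O$, and Theorem~\ref{main} does not formally survive base change. The following statement makes up for this.

\begin{prop}\label{restr}
Let $O\to O_0$ be a surjection of smooth $\Z$-algebras. Let $A$ be an admissible algebra over $O$ of amplitude $[a,a+2h]$, $h\geq1$, and let $A_0=A\otimes_OO_0$. Then the cokernel of $HH_*(A)\to HH_*(A_0)$ is killed by $D(h+1)^2$.
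\end{prop}

\begin{proof}
Complete at a maximal ideal of $O_0$. Choose $x$ so that the kernel of $\Oh\to\Oh_0$ is generated by a subset $t$ of $\{x_2,\dots,x_r\}$. Let $M_j$ and $N^{(j)}$ be the quotients of $M$ and $N$ by the $p^j$-th powers of the variables $t$. For $j=0$, these are the objects attached to $A_0$, over the ring $\fS_0=\fS/(t)$. Lemma~\ref{range} applies to every $M_j$, with $b=a+2h$.

Fix $i\in\{a-1,a\}$, and put
$$
\fM_j=\pi_{i+2h}N^{(j)},\qquad \fM'_j=\pi_iN^{(j)}.
$$
The first module does not change when we invert $\sigma$, and the second does not change when we invert $u$. They are related by the maps $V=u^h$ and $\psi=\sigma^h$. By \eqref{iso} for $A_0$, $\fM_0$ is a module of height $h$ over $\fS_0$. In the same way, $\fM=N_{i+2h}$ is a module of height $h$ over $\fS$. Hence the cokernel $C$ of $\fM\to\fM_0$ is a module of height $h$ over $\fS_0$.

We now use Dwork's trick. Let $I_j\subset\fM_0$ be the image of $\fM_j$. Since $\phi(t)=t^p$, the Frobenius map sends $\fM_j$ to $\fM'_{j+1}$, compatibly with reduction modulo $t$. So $\psi(\phi^*I_j)\subset I_{j+1}$, and the image of $\psi_j$ lies in $I_j$. The higher Koszul homology of a finitely generated module with respect to powers of $t$ is pro-zero. Therefore $I_j$ is the image of $\fM$ for $j\gg0$, and $\psi_j=0$ on $C$. By Lemma~\ref{height}~(i), $p^{e(h)}$ kills $C/EC$.

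We have $M_0[\sigma^{-1}]=N^{(0)}[\sigma^{-1}]/E$. So each of its homotopy groups is an extension of the kernel of $E$ on $\fM_0$, for one parity, by $\fM_0/E\fM_0$, for the other parity. Using Lemma~\ref{height}~(ii), we conclude that $p^e$, $e=e(h)+e(h+1)$, kills the cokernel of
$$
\pi_*(M[\sigma^{-1}])\to\pi_*(M_0[\sigma^{-1}]).
$$

Finally, take a class $y\in\pi_s(M_0/\sigma)$, $a\leq s\leq b$, and choose $0\leq l\leq h$ with $s+2(h-l)\in\{b-1,b\}$. By Proposition~\ref{fact}~(i) and Lemma~\ref{range}~(i), $l!\,y$ lifts to some $\tilde y\in\pi_sM_0$. By Lemma~\ref{range}~(ii), $p^e\sigma^{h-l}\tilde y$ lifts to $\pi_*M$. Map this lifting to $\pi_*(H\otimes_{\Oh} B'_{h-l})$ and take the coefficient of $\gamma_{h-l}$. We get an element of $\pi_sH$ that restricts to a unit multiple of $(h-l)!\,l!\,p^ey$. The integer $(h-l)!\,l!\,p^e$ divides $D(h+1)^2$.
\end{proof}

\begin{theorem}\label{isog}
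Let $A$ be a smooth and proper DG algebra of amplitude $[-d,d]$, $d\geq1$, over a smooth $\Z$-algebra $O$. Put $D=D(2d+1)^3$. Then there are a perfect complex $P$ of abelian groups and $O$-linear maps
$$
CH(A)\xrightarrow{\ \alpha\ }O\otimes_\Z P\xrightarrow{\ \beta\ }CH(A)
$$
such that $\beta\alpha=D\cdot\id$, and $\beta$ is equivariant for the trivial circle action on its source. Consequently, for every commutative $O$-algebra $O'$, the integer $D$ kills all the differentials in the Hodge-to-de Rham spectral sequence of $A\otimes_OO'$ over $O'$.
\end{theorem}

\begin{proof}
Write $C=CH(A)$. Since $A$ is smooth and proper, $CH(A^{opp})$ is the dual complex $C^\vee$. Apply Proposition~\ref{restr}, with $h=2d$, to the algebra $A^{opp}\otimes_\Z A$ and the multiplication map $O\otimes_\Z O\to O$. We see that $D(2d+1)^2\cdot\id$ lifts from $C^\vee\otimes_OC$ to
$$
C^\vee\otimes_\Z C=\operatorname{RHom}_O(C,O\otimes_\Z C).
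$$
Since $C$ is perfect over $O$, the lifting factors through $O\otimes_\Z P$ for some perfect complex $P$ over $\Z$ and some $\Z$-linear map $g:P\to C$. The complex $P$ is a sum of shifts of groups $\Z$ and $\Z/q$. By Theorem~\ref{main}, the map $D(d)\,g$ lifts to $C^{hS^1}$. Since $D(d)$ divides $D(2d+1)$, this gives $\alpha$ and $\beta$. After base change to $O'$, the image of $\beta$ consists of permanent cycles and contains $D\cdot HH_*(A\otimes_OO')$.
\end{proof}

\subsection{Regular base rings.}\label{reg.sub}

For a ramified base, the argument gives a less explicit constant.

\begin{theorem}\label{regular}
Let $O$ be a regular ring, flat and of finite type over $\Z$. Then Theorem~\ref{main} holds for $O$, with $D(h)$ replaced by a positive integer that depends only on $O$ and $h$.
\end{theorem}

\begin{proof}
We may assume that $O$ is a domain of dimension $r$. Its Jacobian ideal over $\Z$ contains an integer $g\geq1$. At maximal ideals that do not contain $g$, the ring is smooth over $\Z$, and nothing changes. At any other maximal ideal, choose an arbitrary regular system of parameters $x$. The derivatives $\Delta_i=\partial E/\partial x_i$ generate the Jacobian ideal in $\Oh=\fS/E$. The equality $E=z-p$ entered the proof of Theorem~\ref{main} in two places.

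The first is Lemma~\ref{roots} with $c=0$. In general, $\phi^{i+1}(E)-\phi^i(E)^p$ is a unit multiple of $p$. By descending induction on $i$, it follows that in $\fS/\phi^j(E)$ we have $\phi^i(E)=E^{p^i}$ for $i<j$ and $p=E^{p^j}$, up to units. So $E_j^h$ divides $p^h$ in this ring, and faithful flatness gives $p^h\in J+(E)$.

The second is Proposition~\ref{fact}. Choose $i$ with $\Delta_i\neq0$ in $\Oh$, and map $\Ss[x]$ to $\Oh[w]$ by adding $w$ to $x_i$. Then $E$ goes to $\Delta_iw$, and $\sigma$ goes to a unit multiple of $\Delta_i\gamma_1$, modulo $\gamma_2,\gamma_3,\dots$. On the $j$-th graded piece, $\iota$ is now multiplication by $j!\Delta_i^j$, up to a unit. So Proposition~\ref{fact} holds with $l!$ replaced by $(l!\Delta_i^l)^l$ in (i), and by $l!\Delta_i^l$ in (ii).

The proof of Theorem~\ref{main} now shows that $p^h(h!\Delta_i^h)^{h+1}$ kills the completed defect for every $i$. Since $p$ divides $g$ and $g\in(\Delta_1,\dots,\Delta_r)$, the integer $(h!)^{h+1}g^{h+rh(h+1)}$ kills it too. The product of this integer and $D(h)$ works at every maximal ideal.
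\end{proof}

\section{Examples with large defect.}\label{exa}

Let $p$ be odd, and put $k=\overline{\mathbb{F}}_p$ and $s=2p-1$. We construct one scheme with a non-torsion Hochschild class that is not a permanent cycle, and then take its powers.

\subsection{The construction.}

Let $\cE$ be an elliptic curve over $W$ with supersingular reduction. The group $C_p$ acts on $P=\cE^p$ by cyclic permutations, and $G=C_p\times C_p$ acts on the abelian scheme
$$
\cA=(P\times P)/\cE
$$
of relative dimension $s$, where $\cE$ is embedded diagonally.

Let $G$ act on a projective space $\mathbb{P}$ over $W$ through a sum of sufficiently many regular representations. This action has a fixed point. By the construction of Serre \cite{Se}, see also \cite{ABM}, there is a smooth complete intersection $Y\subset\mathbb{P}$ of relative dimension $2p+1$ on which $G$ acts freely. The quotient
$$
X=(\cA\times Y)/G
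$$
is smooth and projective of relative dimension $4p$. A point of $Y(W)$ gives a map $\cA\to X$.

\begin{lemma}\label{hodge}
There is a class $\xi\in H^s(X,\calo)$ that restricts to a generator of $H^s(\cA,\calo)\cong W$.
\end{lemma}

\begin{proof}
We have $R\Gamma(\cE,\calo)\cong W\oplus W[-1]$, and a $p$-cycle is an even permutation. So by the K\"unneth formula, a generator of $H^{2p}(P\times P,\calo)$ lifts to $G$-equivariant cohomology. For the $\cE$-torsor $\pi:P\times P\to\cA$, there is an equivariant map $R\pi_*\calo\to R^1\pi_*\calo[-1]\cong\calo[-1]$. It takes our class to a class in $H^s_G(\cA,\calo)$ that lifts a generator of $H^s(\cA,\calo)$. Let $\xi$ be the pullback of this class to $X$.
\end{proof}

\begin{lemma}\label{dr}
The natural map $H^s_{DR}(X_k)\to H^s(\cA_k,\calo)$ is zero.
\end{lemma}

\begin{proof}
In this proof, all schemes are reduced to $k$, and $H^*$ without coefficients means de Rham cohomology. The map $H^j(\mathbb{P})\to H^j(Y)$ is bijective for $j\leq2p$, so every class in $H^s(X)$ comes from $H^s_G(\cA\times\mathbb{P})$. Restricting to a fixed point of $\mathbb{P}$, we see that it suffices to treat classes that come from $H^s_G(\cA)$.

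Identify $\cA$ with $P\times Q$, where $Q=\{(b_0,\dots,b_{p-1})\in\cE^p\mid b_0=0\}$. The first factor $C_p\subset G$ acts on $P$ alone. A generator $\tau$ of the second factor acts by
$$
\tau(a,b)=(a-\delta(b_1),\tau b),\qquad(\tau b)_i=b_{i+1}-b_1,
$$
where $\delta:\cE\to P$ is the diagonal. Our class gives a $\tau$-invariant element $\alpha$ of degree $s$ in $H^*_{C_p}(P)\otimes H^*(Q)$.

Choose $y\in H^1(\cE)$ with non-zero image in $H^1(\cE,\calo)$, and put $\omega=F(y)$, where $F$ is the Frobenius map. Since $\cE$ is supersingular, $\omega$ spans $H^0(\cE,\Omega^1)$, and $F(\omega)=0$. Let $e_j$ be a generator of $H^j(C_p,k)$. For $v\in H^*(\cE)$, let $\Pi(v)\in H^*_{C_p}(P)$ be its external $p$-th power. The $k[C_p]$-module $H^*(\cE)^{\otimes p}$ is the sum of a free module and four lines, spanned by the $p$-th powers of $1$, $y$, $\omega$ and $y\omega$. The last one has degree greater than $s$. Therefore
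$$
\alpha=\sum_je_j\otimes\alpha_j+\sum_je_j\Pi(y)\otimes\eta_j+\sum_je_j\Pi(\omega)\otimes\eta'_j+\alpha',
$$
where $\alpha'$ is a transfer from the trivial subgroup. The image of $\alpha$ in $H^s(\cA,\calo)$ is that of $y^{\otimes p}\otimes\eta_0$. So we must show that $\eta_0$ vanishes in $H^{p-1}(Q,\calo)$.

The map $\delta^*$ kills transfers. For $v\in H^1(\cE)$, we have
$$
\delta^*\Pi(v)=\lambda\,e_{p-1}\otimes F(v)+e_{p-2}\otimes v',\qquad\lambda\in k^*,\quad v'\in H^2(\cE).
$$
Indeed, the component in $e_p\otimes H^0(\cE)$ vanishes by restriction to the origin. The coefficient of $e_{p-1}$ is, up to a unit, the Steenrod operation $P^0$. For a cosimplicial commutative algebra, such as the \v Cech--Alexander complex of $\cE$, this operation is the Frobenius map (\cite{Pr}, \cite[Proposition 1.6]{Pe}).

Since $\alpha$ is $\tau$-invariant, its pullbacks along the two $C_p$-equivariant maps $b\mapsto(0,b)$ and $b\mapsto(\delta(-b_1),\tau b)$ from $Q$ to $\cA$ agree. Compare the coefficients of $e_{p-1}$. Using $e_1e_{p-2}=0$ and $F(\omega)=0$, we get
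\begin{equation}\label{rel}
\alpha_{p-1}-\tau^*\alpha_{p-1}=\pm\lambda\,b_1^*\omega\cdot\tau^*\eta_0.
\end{equation}
Now $H^*(Q)=\Lambda^*(Iy)\otimes\Lambda^*(I\omega)$, where $I\subset k[C_p]$ is the augmentation ideal, and the coordinate $b_1$ corresponds to $\tau-1\in I$. This decomposition is $\tau$-equivariant. Project \eqref{rel} to $\Lambda^{p-1}(Iy)\otimes I\omega\cong I$. If $\eta_0$ had a non-zero component in $\Lambda^{p-1}(Iy)\cong H^{p-1}(Q,\calo)$, we would get $\tau-1\in(\tau-1)I$, which is false.
\end{proof}

\subsection{Passage to cyclic homology.}

For a smooth proper $W$-scheme $X$, the complexes that compute $HH$, $HC^-$ and $HP$ carry compatible functorial filtrations, which are decreasing, complete and exhaustive. Their $i$-th graded pieces are
$$
R\Gamma(X,\Omega^i)[i],\qquad R\Gamma(X,\Omega^{\geq i})[2i],\qquad R\Gamma_{DR}(X)[2i],
$$
by \cite[Theorem 1.17]{BMS2}. Any $c\in\Z_p^*$ acts on these filtered complexes by an Adams operation $\psi^c$, which is multiplication by $c^i$ on the $i$-th graded piece (\cite[Section 9.4]{BMS2}, see also \cite{R}). The last two graded pieces coincide for $i\leq0$. So after dividing by the first step of the filtration, we see that $HC^-_{-s}(X)\to H^s(X,\calo)$ extends to a $\psi^c$-invariant map
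$$
\rho:HP_{-s}(X)\to H^s(X,\calo).
$$

\begin{lemma}\label{hp}
For the scheme $X$ constructed above, no class in the image of $\rho$ restricts to a generator of $H^s(\cA,\calo)$.
\end{lemma}

\begin{proof}
Take $v\in HP_{-s}(X)$. The $i$-th graded piece of this group is a subquotient of $H^{s+2i}_{DR}(X)$. The lowest one has $i=1-p$ and comes from $H^1_{DR}(X)$. The function $\sum a_i-\sum b_i$ on $P\times P$ defines a map $X\to\cE$. It induces an isomorphism from $H^1_{DR}(\cE)$ to $H^1_{DR}(X)=H^1_{DR}(\cA)^G$. Subtracting from $v$ the pullback of a class in $HP_{-s}(\cE)=H^1_{DR}(\cE)$, we may assume that $v$ has filtration at least $2-p$. This does not change $\rho(v)$, since $H^s(\cE,\calo)=0$.

Let $c$ be a primitive root modulo $p$. The class $v'=\prod_{i=1}^{p-2}(\psi^c-c^{-i})\,v$ has filtration at least $0$, and $\rho(v')$ is a unit multiple of $\rho(v)$. Hence $\rho(v)$ comes from $H^s_{DR}(X)$, and we conclude by Lemma~\ref{dr}.
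\end{proof}

\begin{theorem}\label{example}
For every odd prime $p$ and every $l\geq1$, there is a smooth projective scheme of relative dimension $4pl$ over an \'etale $\Z$-algebra such that the cokernel of $HC^-_*\to HH_*$, and hence the defect, contains an element of order $p^l$.
\end{theorem}

\begin{proof}
We can choose $\cE$ and $Y$ over the strict henselization of $\Z_{(p)}$, so that $X$ descends to an \'etale $\Z$-algebra. By flat base change, it suffices to treat $X^l$ over $W$. Put $K=W[1/p]$.

Let $S$ be any smooth proper $W$-scheme. By Theorem~\ref{main}, $HC^-_*(S)\otimes K$ embeds into $HP_*(S)\otimes K$. This embedding defines a filtration of $HP_*(S)/\text{torsion}$ by saturated sublattices. Splitting the filtration, we find a homogeneous $W[u^{\pm1}]$-basis of $HP_*(S)/\text{torsion}$ that is also a $K[u]$-basis of $HC^-_*(S)\otimes K$. Its $W[u]$-span is the intersection of these two modules. Let
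$$
L(S)\subset HH_*(S)\otimes K
$$
be the lattice spanned by the reduction of this basis modulo $u$. It does not depend on the basis, and it contains the image of $HC^-_*(S)$. By the K\"unneth formula, a tensor product of such bases is again such a basis. Hence $L(X^l)=L(X)^{\otimes l}$.

Regard the class $\xi$ of Lemma~\ref{hodge} as an element of $HH_{-s}(X)$, by means of the natural map from $\calo_X$ to its Hochschild complex. If $\xi$ were in $L(X)$, it would lie in the image of $\rho$ modulo torsion. This is impossible by Lemma~\ref{hp}. So one coordinate of $\xi$ in a basis of $L(X)$ has negative valuation. Therefore $p^{l-1}\xi^{\otimes l}\notin L(X^l)$, and this class does not lift to $HC^-_*(X^l)$. Since the cokernel is torsion, the order of $\xi^{\otimes l}$ in it is divisible by $p^l$.
\end{proof}

\begin{remark}
Let $D_{\min}(d)$, $d\geq2$, be the least positive integer that kills the defect of every smooth and proper DG algebra of amplitude $[-d,d]$ over every smooth $\Z$-algebra. By Theorems~\ref{main} and~\ref{example}, this integer exists, and for odd $p$ we have
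$$
\Bigl\lfloor\frac{d}{4p}\Bigr\rfloor\leq v_p\bigl(D_{\min}(d)\bigr)\leq\frac{2(d-2)}{p-1}.
$$
In particular, $\log D_{\min}(d)$ has order of growth $d\log d$. The structure sheaves of our examples are also admissible in the sense of Definition~\ref{adm}~(b). So the localization of $O$ in the proof of \cite[Theorem 6.4]{K1} cannot be avoided.
\end{remark}

\end{document}
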